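# Polynomial relaxation and anomalous spin transport in the boundary-driven Heisenberg chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** The $XXZ$ spin-1/2 chain with Lindblad baths on its two end spins is shown to relax in polynomial time. For every anisotropy $\Delta\neq0$, every coupling strength, and unbiased or weakly biased baths, the Liouvillian gap of a chain of $n$ spins is at least $c\,n^{-8}$. Every initial state approaches the steady state within time $O(n^9)$. The proof uses a reducible Lax operator, which produces an exact magnon ladder operator, and a flux identity for that ladder. Related operators determine the type of transport in the steady state. The linear conductance $G_n$ stays bounded away from zero for $0<|\Delta|<1$. For the isotropic chain we prove $G_n\to0$ and $nG_n\to\infty$, so transport is not ballistic and does not obey Fourier's law. Finally, for $\Delta\neq0$ and any fixed nonzero bias below the maximal one, the current is at least $c\,n^{-2}$.

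## 1. Introduction

A spin chain with Hamiltonian dynamics in the bulk and Markovian baths [1] at its ends is a basic model of nonequilibrium quantum physics. Its best studied example is the $XXZ$ chain [2, 3]. At maximal bias its steady state has an exact matrix product form [4], and Prosen, Ilievski and Popkov [5] identified the Yang–Baxter structure behind this solution. That structure supplies quasi-local conservation laws of the closed chain [6, 7]. It has also led to a Bethe ansatz for the steady state in the limit of strong dissipation [8].

Two basic questions about the open chain are not answered by these solutions. The first is how long the chain takes to reach its steady state. Numerical work on integrable chains typically finds a Liouvillian gap of order $n^{-3}$, and boundary dissipation cannot give more than $O(1/n)$ [9]. Polynomial lower bounds are available for quasi-free chains [10, 11]. General hypocoercive estimates for Lindblad equations [12–14] need a quantitative bound on how well the damped sites observe the rest of the system. We know of no such bound for the interacting $XXZ$ chain that is better than exponential in $n$. The difficulty is real: for $|\Delta|>1$ the chain has bound states with exponentially small velocities.

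The second question is how the current depends on $n$ below maximal bias, where no exact solution is known. In linear response, simulations find a constant current for $|\Delta|<1$ and an anomalous law $n^{-1/2}$ at the isotropic point [3]. At large bias and $|\Delta|>1$ they find insulating behaviour [15], and at maximal bias the current is exponentially small [4]. To our knowledge, neither ballistic transport nor anomalous transport has been proved for this model in linear response at fixed coupling.

In this paper we use the Lax operator to estimate the Lindblad equation in regimes where it cannot be solved. Our main result is a polynomial bound on the relaxation time for every $\Delta\ne0$ (Theorem 1). The mechanism is that a magnon crossing the chain displaces everything it meets, including the slow bound states. We also prove that the steady state is ballistic for $0<|\Delta|<1$ and lies strictly between ballistic and diffusive for $|\Delta|=1$ (Theorem 2). The current cannot be exponentially small at any fixed nonzero bias below the maximal one (Theorem 3).

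Several ingredients are borrowed. The algebra rests on Sutherland's relation [16] and on fusion [17]. The flux identity is a positive commutator argument in the spirit of Mourre [18], and the passage to exponential decay is a theorem of Wei [19]. The auxiliary channel of Section 3.3 is a collision model of the kind studied in [20]. Lemma 4 is an analogue of the variational principles for non-reversible Markov chains [21]. Our test operators are built from the charges of [6, 7, 22]. Quadratically extensive charges, and products of a charge with the magnetization, were used to bound diffusion in closed chains in [23, 24]. The divergence of the diffusion constant of the closed isotropic chain was derived in [25].

Section 2 defines the model and recalls the Lax operator. Section 3 proves the relaxation theorem, and Section 4 treats the current. Section 5 states what remains open. Two finite-dimensional calculations are given in the appendices.

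## 2. The boundary-driven chain and its Lax operator

We consider $n\geq2$ spins with Hamiltonian

$$H=\sum_{x=1}^{n-1}h_{x,x+1},\qquad h=2\sigma^+\otimes\sigma^-+2\sigma^-\otimes\sigma^++\Delta\,\sigma^z\otimes\sigma^z, \tag{2.1}$$

and the Lindblad generator

$$\mathcal L_\mu\rho=-i[H,\rho]+\varepsilon(\mathcal D_L+\mathcal D_R)\rho,\qquad \varepsilon>0. \tag{2.2}$$

With $\mathcal D[A]\rho=2A\rho A^\dagger-\{A^\dagger A,\rho\}$ and $p_\pm=(1\pm\mu)/2$, the baths are

$$\mathcal D_L=p_+\mathcal D[\sigma_1^+]+p_-\mathcal D[\sigma_1^-],\qquad \mathcal D_R=p_+\mathcal D[\sigma_n^-]+p_-\mathcal D[\sigma_n^+]. \tag{2.3}$$

The bias $\mu=1$ gives the model of [4, 5].

Let $\tau$ be the normalized trace, $\langle A,B\rangle=\tau(A^\dagger B)$ and $\|A\|^2=\langle A,A\rangle$. The operator norm is $\|\cdot\|_\infty$ and the usual trace norm is $\|\cdot\|_1$. We write $P_x$ for the normalized partial trace over site $x$, viewed as an orthogonal projection on operators, and $Q_x=1-P_x$. The normalized partial trace over an auxiliary space is $P_{\rm a}$. The magnetization is $M=\sum_{x=1}^n\sigma_x^z$. Constants $c,C>0$ depend only on $\Delta$ and $\varepsilon$ unless stated otherwise.

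The generator splits as

$$\mathcal L_\mu=-i[H,\cdot\,]-\varepsilon(\Gamma_1+\Gamma_n)+\varepsilon\mu(\mathcal D'_1+\mathcal D'_n). \tag{2.4}$$

Here $\Gamma_x$ multiplies $1,\sigma^+,\sigma^-,\sigma^z$ on site $x$ by $0,1,1,2$, so that $Q_x\le\Gamma_x\le2Q_x$. The one-site maps $\mathcal D'_x$ satisfy $P_x\mathcal D_x'=0$, $\mathcal D_1'1=2\sigma_1^z$ and $\mathcal D_n'1=-2\sigma_n^z$.

Conjugation by $\prod_{x\ \rm even}\sigma_x^z$, followed by complex conjugation, changes the sign of $\Delta$ in (2.2). It preserves the baths, the norms and every $\sigma^z_x$. We therefore assume $\Delta>0$ in all proofs.

We often add two fictitious sites $0$ and $n+1$. The Hamiltonian and magnetization of this extended chain are denoted by $H^+$ and $M^+$.

### 2.1. Sutherland's relation

Write $\Delta=\cosh\eta$, with $\eta\ge0$ or $\eta=i\gamma$, $0<\gamma<\pi/2$. Put $[x]_\eta=\sinh(\eta x)/\sinh\eta$, which equals $x$ at $\eta=0$. In all cases $\overline{[x]_\eta}=[\bar x]_\eta$.

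Let $S^z,S^\pm$ act on an auxiliary space, with $[S^z,S^\pm]=\pm S^\pm$ and $[S^+,S^-]=[2S^z]_\eta$. The Lax operator and its derivative are

$$L(u)=[u+S^z\sigma^z]_\eta+S^-\sigma^++S^+\sigma^-,\qquad L'(u)=\cosh\eta(u+S^z\sigma^z). \tag{2.5}$$

On Lax operators and their entries a prime means $(\sinh\eta/\eta)\,\partial_u$. Sutherland's relation reads

$$[h_{12},L_1L_2]=2(L_1L_2'-L_1'L_2), \tag{2.6}$$

where subscripts label physical sites. Entry by entry, it reduces to the commutation relations and to $[x\pm1]_\eta=\Delta[x]_\eta\pm\cosh\eta x$.

By the Leibniz rule, (2.6) also holds for a product of Lax operators with different auxiliary spaces, and after multiplication by a scalar function of $u$. Summing over bonds gives

$$[H^+,L_0\cdots L_{n+1}]=2\big(L_0\cdots L_nL'_{n+1}-L_0'L_1\cdots L_{n+1}\big). \tag{2.7}$$

## 3. Polynomial relaxation

**Theorem 1.** Let $\Delta\ne0$ and $\varepsilon>0$. There are constants $c,C>0$ such that the following holds for all $n\ge2$ and all traceless operators $f$.

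(i) For every real $\omega$,

$$\|f\|\le Cn^4\big(\|[H,f]-\omega f\|+\|Q_1f\|+\|Q_nf\|\big). \tag{3.1}$$

(ii) For $|\mu|\le cn^{-4}$ and $t\ge0$,

$$\|e^{t\mathcal L_\mu}f\|\le e^{\pi/2}\,e^{-ct/n^8}\|f\|. \tag{3.2}$$

In this range of $\mu$ the steady state $\rho_\infty$ is unique and the Liouvillian gap is at least $cn^{-8}$. Every initial state $\rho$ satisfies

$$\|e^{t\mathcal L_\mu}\rho-\rho_\infty\|_1\le7\cdot2^{n/2}e^{-ct/n^8}. \tag{3.3}$$

**Proof.** Lemma 1 below provides a unitary $U$ acting on an auxiliary space $\mathbb C^3$ and one spin. Let $T=U_1\cdots U_n$ be its monodromy matrix. Lemmas 2 and 3 will show that

$$\|[f,T]\|^2\le Cn^2\,\|f\|\,\|[H^+,f]-\omega f\|, \tag{3.4}$$

$$\|f\|\le Cn\,\|[f,T]\|. \tag{3.5}$$

Together these give $\|f\|\le Cn^4\|[H^+,f]-\omega f\|$. Since

$$[H^+,f]=[H,f]+[h_{01},Q_1f]+[h_{n,n+1},Q_nf],$$

part (i) follows.

For (ii), work on the space of traceless operators, which $\mathcal L_\mu$ preserves. Put $q^2=\|Q_1f\|^2+\|Q_nf\|^2$. By (2.4) and $P_x\mathcal D'_x=0$,

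$${\rm Re}\langle f,\mathcal L_\mu f\rangle\le-\varepsilon q^2+C|\mu|\,q\|f\|\le-\tfrac\varepsilon2q^2+C_1\mu^2\|f\|^2 .$$

Thus $\mathcal A=C_1\mu^2-\mathcal L_\mu$ is accretive. For $g=(\mathcal A-i\omega)f$ we obtain

$$q^2\le C\|f\|\|g\|,\qquad \|[H,f]-\omega f\|\le\|g\|+Cq+C|\mu|\|f\|.$$

Inserting these in (3.1) gives

$$\|f\|\le Cn^4\Big(\|g\|+\sqrt{\|f\|\|g\|}+|\mu|\|f\|\Big).$$

When $|\mu|n^4$ is small enough, this implies $\|f\|\le C_2n^8\|g\|$, uniformly in $\omega$ and $\mu$.

Wei's theorem [19] states that an m-accretive operator $\mathcal A$ on a Hilbert space satisfies $\|e^{-t\mathcal A}\|\le e^{\pi/2-t\Psi}$, where

$$\Psi=\inf\{\|(\mathcal A-i\omega)f\|:\omega\in\mathbb R,\ \|f\|=1\}.$$

In finite dimension every accretive operator is m-accretive. So $e^{t\mathcal L_\mu}$ decays at rate at least $1/(C_2n^8)-C_1\mu^2$. This proves (3.2) for small $c$.

Finally, for two states $\rho,\rho'$ put $f=2^n(\rho-\rho')$. Then $\|\rho-\rho'\|_1\le\|f\|\le2^{(n+1)/2}$. Applying the first inequality at time $t$ and the second at time $0$ gives (3.3). $\square$

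It remains to construct $U$ and to prove (3.4) and (3.5).

### 3.1. A reducible Lax operator

**Lemma 1.** For $\Delta>0$ there are operators $U,U'$ on $\mathbb C^3\otimes\mathbb C^2$, and columns $w=(w_+,w_0,w_-)^T$ and $w'$ of $2\times2$ matrices, with the following properties.

(a) Relation (2.6) holds for the pair

$$\mathbf L=\begin{pmatrix}U&w\\0&1\end{pmatrix},\qquad \mathbf L'=\begin{pmatrix}U'&w'\\0&0\end{pmatrix}. \tag{3.6}$$

(b) $U$ is unitary, and $K=U'U^\dagger$ is Hermitian.

(c) The entries $w_+,w_0,w_-$ are nonzero multiples of $\sigma^-,\sigma^z,\sigma^+$, respectively. Moreover $w'_\alpha=\varkappa_\alpha w_\alpha$ with ${\rm Im}\,\varkappa_\alpha>0$.

(d) There is $\kappa<1$ such that $\|Q(U^\dagger\sigma U)\|\le\kappa\|\sigma\|$ for every traceless $2\times2$ matrix $\sigma$. Here $Q$ acts on the physical spin.

The operator $\mathbf L$ is a product of two spin-1/2 Lax operators at the fusion point. Usually one keeps only its spin-1 block $U$. We also keep the off-diagonal block $w$. The proof is the explicit calculation in Appendix A.

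### 3.2. The flux identity

**Lemma 2.** Inequality (3.4) holds for every operator $f$ on sites $1,\dots,n$ and every real $\omega$.

**Proof.** In this proof, subscripts $0,\dots,n+1$ on $U,w,w',K$ label sites. The upper right block of $\mathbf L_0\cdots\mathbf L_{n+1}$ is the column

$$Z=\sum_{x=0}^{n+1}U_0\cdots U_{x-1}\,w_x . \tag{3.7}$$

This is our ladder operator. Since $U$ is unitary, its entries have operator norm at most $Cn$. The upper right block of (2.7) is

$$[H^+,Z]=2U_0T\,w'_{n+1}-2K_0(Z-w_0)-2w_0'.$$

Equivalently,

$$(H^++2K_0)Z-ZH^+=2U_0T\,w'_{n+1}+2(K_0w_0-w_0'). \tag{3.8}$$

Take the commutator with $f$, which commutes with everything supported on sites $0$, $n+1$ and the auxiliary space. Define

$$Y=[f,Z],\qquad X=U_0[f,T],\qquad g=[H^+,f]-\omega f .$$

Then (3.8) gives

$$(H^++2K_0-\omega)Y-YH^+=2Xw'_{n+1}+[g,Z]. \tag{3.9}$$

Multiply by $Y^\dagger$ from the left and take $\tau$ over the spins. The left side becomes real, because $H^++2K_0-\omega$, $H^+$ and $Y^\dagger Y$ are Hermitian. Hence

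$$2\,{\rm Im}\,\tau(Y^\dagger Xw'_{n+1})=-{\rm Im}\,\tau(Y^\dagger[g,Z]). \tag{3.10}$$

The right side has modulus at most $Cn^2\|f\|\|g\|$.

On the left, write $Y=Y_<+Xw_{n+1}$, where $Y_<$ collects the terms $x\le n$ of (3.7). Neither $Y_<$ nor $X$ acts on site $n+1$, and the entries of $w'$ are traceless. So $Y_<$ does not contribute. The three entries of $w$ are mutually orthogonal, and Lemma 1(c) gives

$${\rm Im}\,\tau(Y^\dagger Xw'_{n+1})=\sum_{\alpha}\tau\big((X^\dagger X)_{\alpha\alpha}\big)\,\|w_\alpha\|^2\,{\rm Im}\,\varkappa_\alpha\ \ge\ c\|X\|^2 .$$

Since $\|X\|=\|[f,T]\|$, this proves (3.4). $\square$

Equation (3.10) is a balance of flux. The wave $Y$ vanishes to the left of the chain. To the right it has amplitude $[f,T]$ and moves in one direction only. Such a wave needs a source, and the only source is $g$.

### 3.3. The cascade of auxiliary spins

**Lemma 3.** Inequality (3.5) holds for every traceless $f$.

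**Proof.** Define $\Phi f=P_{\rm a}(T^\dagger fT)$. This map preserves the trace, is a contraction for $\|\cdot\|$, and satisfies $\|f-\Phi f\|\le\|[f,T]\|$.

The traceless operators form the orthogonal sum $\bigoplus_{x=1}^n\mathcal H_x$. Here $\mathcal H_x$ consists of the operators supported on sites $x,\dots,n$ with $Q_xf=f$. For $f\in\mathcal H_x$ the factors $U_1,\dots,U_{x-1}$ cancel, so

$$\Phi f=P_{\rm a}\big(U_n^\dagger\cdots U_x^\dagger\,f\,U_x\cdots U_n\big)\in\bigoplus_{y\ge x}\mathcal H_y .$$

The projection $Q_x$ commutes with $P_{\rm a}$ and with conjugation by $U_y$ for $y>x$. Lemma 1(d) therefore gives

$$\|Q_x\Phi f\|\le\|Q_x(U_x^\dagger fU_x)\|\le\kappa\|f\| .$$

Thus $\Phi$ is block triangular. Its diagonal blocks have norm at most $\kappa$, and its other blocks have norm at most $1$.

Expand $\Phi^k$ over nondecreasing sequences $x_0\le\dots\le x_k$ of block indices. For $k\ge n$ there are at most $\binom{n+k}{n}$ sequences, and each uses at least $k-n$ diagonal blocks. For $k=An$ with an integer $A\geq 2$, the norm on traceless operators therefore satisfies

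$$\|\Phi^k\|\le\binom{n+k}{n}\kappa^{k-n}\le\big(e(1+A)\kappa^{A-1}\big)^n .$$

Choose $A$, depending only on $\kappa$, so that this is at most $1/2$. Then

$$\tfrac12\|f\|\le\|f-\Phi^kf\|\le k\|f-\Phi f\|\le An\|[f,T]\|.\qquad\square$$

## 4. The steady-state current

The magnetization current entering from the left bath, and the linear conductance, are

$$j=2\varepsilon\big(\mu-{\rm Tr}\,\rho_\infty\sigma_1^z\big),\qquad G_n=\partial_\mu j\,\big|_{\mu=0}. \tag{4.1}$$

By Theorem 1, $\mathcal L_0$ is invertible on traceless operators. So $\rho_\infty$ is analytic near $\mu=0$ and $G_n$ is well defined.

**Theorem 2.** Fix $\varepsilon>0$.

(i) If $0<|\Delta|<1$, then $c\le G_n\le8\varepsilon$ for all $n$.

(ii) If $|\Delta|=1$, then $G_n\to0$ and $nG_n\to\infty$ as $n\to\infty$.

**Theorem 3.** Let $\Delta\ne0$, $\varepsilon>0$ and $0<\mu<1$. The steady state is unique, and $j\ge c(\Delta,\varepsilon,\mu)\,n^{-2}$ for all $n\ge4$.

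We first derive an inequality that turns almost conserved operators into bounds on $G=G_n$. The theorems are proved in Sections 4.2–4.4.

### 4.1. Bounds from almost conserved operators

Write $\rho_\infty=2^{-n}(1+\mu f+O(\mu^2))$, with $f$ Hermitian and traceless. Put $f_L=f-M$ and $f_R=f+M$. The first order of $\mathcal L_\mu\rho_\infty=0$ is

$$-i[H,f]=\varepsilon\Gamma_1f_L+\varepsilon\Gamma_nf_R . \tag{4.2}$$

Pairing this with $M$ and using (4.1) gives

$$G=-\varepsilon\langle M,\Gamma_1f_L\rangle=\varepsilon\langle M,\Gamma_nf_R\rangle. \tag{4.3}$$

Pairing it with $f$ then gives

$$\|Q_1f_L\|^2+\|Q_nf_R\|^2\le\langle f_L,\Gamma_1f_L\rangle+\langle f_R,\Gamma_nf_R\rangle=2G/\varepsilon. \tag{4.4}$$

In particular $0\le G\le2\varepsilon\|Q_1f_L\|\le2\varepsilon\sqrt{2G/\varepsilon}$, so $G\le8\varepsilon$.

Call an operator $X$ on the extended chain *admissible* if $P_0P_{n+1}[H^+,X]=0$. Define

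$$J(X)=\langle i[H^+,X],\,\sigma_0^z-\sigma_{n+1}^z\rangle,\qquad \Pi_L=1-P_0P_1,\qquad \Pi_R=1-P_nP_{n+1}.$$

**Lemma 4.** For admissible $X$ and real $\beta$,

$$|J(X)-\beta G|\le C\sqrt G\,\big(\|\Pi_LX\|+\|\Pi_R(X-\beta M^+)\|\big). \tag{4.5}$$

**Proof.** Let $f^+=f+\sigma_0^z-\sigma_{n+1}^z$. Each bond term conserves magnetization, so (4.2) gives $-i[H^+,f^+]=g_L+g_R$ with

$$g_L=\varepsilon\Gamma_1f_L-i[h_{01},Q_1f_L],\qquad g_R=\varepsilon\Gamma_nf_R-i[h_{n,n+1},Q_nf_R].$$

Both have norm at most $C\sqrt G$ by (4.4). They satisfy $\Pi_Lg_L=g_L$ and $\Pi_Rg_R=g_R$. Also $\langle M^+,g_R\rangle=G$ by (4.3). Admissibility implies $\langle[H^+,X],f\rangle=0$, and hence

$$J(X)=\langle i[H^+,X],f^+\rangle=\langle\Pi_LX,g_L\rangle+\langle\Pi_R(X-\beta M^+),g_R\rangle+\beta G .$$

The Cauchy–Schwarz inequality finishes the proof. $\square$

### 4.2. The easy-plane chain

**Proof of Theorem 2(i).** We use the operator of [6, 7], which is the first derivative of the transfer matrix of [4, 5]. Take $\eta=i\gamma$, $u=\pi/(2\gamma)$ and the representation

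$$S^z|k\rangle=(s-k)|k\rangle,\qquad S^+|k\rangle=[k]_\eta|k-1\rangle,\qquad S^-|k\rangle=[2s-k]_\eta|k+1\rangle,$$

with $k\geq0$. For $\tilde L=\sin\gamma\,L$ we have $\tilde L'=-\sin\gamma\,\sin(\gamma S^z)\,\sigma^z$. At $s=0$,

$$\tilde L|k\rangle=\cos(\gamma k)|k\rangle-\sin(\gamma k)\,\sigma^+|k+1\rangle+\sin(\gamma k)\,\sigma^-|k-1\rangle. \tag{4.6}$$

Take the $\langle0|\cdot|0\rangle$ element of (2.7) and differentiate in $s$ at $s=0$. The result is

$$[H^+,X]=\sigma_0^z-\sigma_{n+1}^z,\qquad X=\sum_{0\le x<y\le n+1}\sigma_x^-\,\langle1|\tilde L_{x+1}\cdots\tilde L_{y-1}|1\rangle\,\sigma_y^+ .$$

So $X$ is admissible and $|J(X)|=2$.

Different paths of the index $k$ give orthogonal words in $1,\sigma^+,\sigma^-$. The squared norms of the three terms in (4.6) are $\cos^2\gamma k$, $\frac12\sin^2\gamma k$ and $\frac12\sin^2\gamma k$. They define a Markov chain absorbed at $0$. At each visit to $1$, this chain is absorbed with probability $\frac12\sin^2\gamma$. Therefore

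$$\sum_{\ell\ge0}\|\langle1|\tilde L_1\cdots\tilde L_\ell|1\rangle\|^2\le2/\sin^2\gamma .$$

Terms of $X$ with different $(x,y)$ are orthogonal. It follows that $\|\Pi_LX\|$ and $\|\Pi_RX\|$ are at most $1/\sin\gamma$. Lemma 4 with $\beta=0$ gives $G\ge c$. $\square$

### 4.3. The isotropic chain

**Proof of Theorem 2(ii).** Let $\vec S$ be an auxiliary spin of size $r-\frac12$, with $r$ a positive integer. Put $\Sigma_x=\frac12+\vec S\cdot\vec\sigma_x$. The spin algebra gives

$$\Sigma_x^2=r^2,\qquad P_x(\Sigma_xS^z\Sigma_x)=(r^2-1)S^z. \tag{4.7}$$

For real $\lambda$ define

$$R_x=\frac{\Sigma_x+i\lambda}{r+i\lambda},\qquad T_{[k,l]}=R_l\cdots R_k,\qquad \nu=\frac1{r^2+\lambda^2}.$$

The operator $R_x$ is unitary and proportional to $L_x(\frac12+i\lambda)$. In this subsection $T=T_{[0,n+1]}$.

Since $h$ is symmetric, (2.7) also holds with the order of sites reversed. With $L^{-1}=\nu(\Sigma-i\lambda)$ and $L'=1$ it becomes

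$$T\hat H=(H^++2\nu\Sigma_{n+1})T,\qquad \hat H:=H^++2\nu\Sigma_0 . \tag{4.8}$$

A commutator with $\Sigma_0$ is annihilated by $P_0P_{\rm a}$. So for any operator $\mathbf X$ on the chain and the auxiliary space,

$$P_0[H^+,P_{\rm a}\mathbf X]=P_0P_{\rm a}[\hat H,\mathbf X]. \tag{4.9}$$

The commutator $[\Sigma,S^z]$ anticommutes with $\Sigma$. Hence (4.8) gives

$$i[\hat H,T^\dagger S^zT]=-2i\nu^2\,T_{[0,n]}^\dagger\,[\Sigma_{n+1},S^z]\,\big(r^2-\lambda^2+2i\lambda\Sigma_{n+1}\big)\,T_{[0,n]}. \tag{4.10}$$

Define the vector operator $\vec O_{[k,l]}=P_{\rm a}(T_{[k,l]}^\dagger\vec S\,T_{[k,l]})$. Its components have operator norm at most $r$. Cyclicity of the partial trace gives $P_k\vec O_{[k,l]}=\vec O_{[k+1,l]}$. Conservation of $2S^z+\sum_x\sigma_x^z$ gives

$$2O^z_{[k,l]}=\sum_{x=k}^l\Big(\sigma_x^z-P_{\rm a}\big(T_{[k,x]}^\dagger\sigma_x^zT_{[k,x]}\big)\Big). \tag{4.11}$$

Let $\mathfrak h$ be the Hilbert space completion of the local operators on sites $x\le0$. The operators $O^z_{[k,0]}$ form a bounded martingale, so they converge in $\mathfrak h$ as $k\to-\infty$. Call the limit $o_r$. Its projection onto the window $[k,0]$ is $O^z_{[k,0]}$.

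We shall twice use Mazur's lemma: a weak limit in a Hilbert space is a norm limit of finite convex combinations of the sequence. Fix $0<\vartheta<1$.

*Step 1: $G_n\to0$.* Take $\lambda=0$. The right side of (4.10) is then annihilated by $P_{n+1}$, so $O^z_{[0,n+1]}$ is admissible by (4.9). It is a real symmetric matrix. Its commutator with $H^+$ thus has zero diagonal, and $J(O^z_{[0,n+1]})=0$.

As $r\to\infty$, normalized traces of products of components of $\vec S/r$ converge to averages over a unit vector $\vec e$. In this limit $R_x$ becomes $\vec e\cdot\vec\sigma_x$. The average of $(\vec e\cdot\vec\sigma)\sigma^z(\vec e\cdot\vec\sigma)$ is $-\sigma^z/3$. By (4.11), for each fixed $k$,

$$O^z_{[k,0]}\to\tfrac23\sum_{x=k}^0\sigma_x^z .$$

Let $\Pi=1-P_{-1}P_0$. Only the last two terms of (4.11) survive $\Pi$, so $\|\Pi o_r\|\le2$. Therefore $\Pi o_r$ converges weakly to $\frac23(\sigma_{-1}^z+\sigma_0^z)$. Choose a finite convex combination such that

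$$\Big\|\tfrac32\sum_rc_r\Pi o_r-\sigma_{-1}^z-\sigma_0^z\Big\|\le\vartheta .$$

Let $X=\frac32\sum_rc_rO^z_{[0,n+1]}$, where each term uses its own auxiliary spin. After a translation, $X$ is the projection of $\frac32\sum_rc_ro_r$ onto a window. Hence $\|\Pi_R(X-M^+)\|\le\vartheta$. Convergence of the martingales gives $\|\Pi_LX\|\to0$ as $n\to\infty$. Lemma 4 with $\beta=1$ now yields $\limsup G_n\le C^2\vartheta^2$. Since $\vartheta$ is arbitrary, $G_n\to0$.

*Step 2: a family of operators with nonzero $J$.* On an interval $[k,l]$ define

$$\mathbf Y=\sum_{x=k}^lT_{[k,x-1]}^\dagger(\vec S\cdot\vec\sigma_x)T_{[k,x-1]},\qquad \mathbf M=2S^z+\sum_{x=k}^l\sigma_x^z .$$

Up to an additive scalar, $T^\dagger\partial_\lambda T=i\nu\mathbf Y$ on $[0,n+1]$. Differentiating (4.8) in $\lambda$ therefore gives

$$i[\hat H,\mathbf Y]=4\lambda\nu\big(T_{[0,n]}^\dagger(\vec S\cdot\vec\sigma_{n+1})T_{[0,n]}-\vec S\cdot\vec\sigma_0\big). \tag{4.12}$$

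The operator $\mathbf M$ commutes with $\hat H$, $\mathbf Y$ and every $R_x$ in the interval. From now on take $\lambda=r$, and set

$$\mathbf X=\mathbf M\mathbf Y+\nu^{-1}T_{[k,l]}^\dagger S^zT_{[k,l]},\qquad X^{(r)}_{[k,l]}=P_{\rm a}\mathbf X .$$

On $[0,n+1]$, equations (4.10) and (4.12) combine to

$$i[\hat H,\mathbf X]=\frac2r\Big(T_{[0,n]}^\dagger\mathbf B\,T_{[0,n]}-\mathbf M\,\vec S\cdot\vec\sigma_0\Big), \tag{4.13}$$

$$\mathbf B=\mathbf M\,\vec S\cdot\vec\sigma_{n+1}+\Sigma_{n+1}S^z\Sigma_{n+1}-r^2S^z .$$

By (4.7), $P_{n+1}\mathbf B=S^z+(r^2-1)S^z-r^2S^z=0$. Also $P_0P_{\rm a}(\mathbf M\,\vec S\cdot\vec\sigma_0)=0$. So $X^{(r)}=X^{(r)}_{[0,n+1]}$ is admissible.

The operator $i[H^+,X^{(r)}]$ is orthogonal to $M^+$, and by admissibility also to $\sigma_1^z,\dots,\sigma_n^z$. Using (4.9) and (4.13), we find

$$J(X^{(r)})=-2\langle i[H^+,X^{(r)}],\sigma_{n+1}^z\rangle=-\frac4r\,\tau(\mathbf B\sigma^z_{n+1}).$$

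The first term of $\mathbf B$ contributes $2\tau((S^z)^2)$ to the trace, and the third contributes nothing. The second also contributes $2\tau((S^z)^2)$, by (4.7) and the identity $\Sigma\sigma^z\Sigma=r^2(\sigma^z+2S^z)-2\Sigma S^z\Sigma$. Since $\tau((S^z)^2)=(r^2-\frac14)/3$,

$$J(X^{(r)})=-\frac{16}{3r}\Big(r^2-\frac14\Big)\le-4r. \tag{4.14}$$

These operators are consistent under partial traces at both ends:

$$P_kX^{(r)}_{[k,l]}=X^{(r)}_{[k+1,l]},\qquad P_lX^{(r)}_{[k,l]}=X^{(r)}_{[k,l-1]}. \tag{4.15}$$

For the first identity, $P_kP_{\rm a}$ removes the outer conjugation by $R_k$. It then annihilates the terms $\mathbf M\,\vec S\cdot\vec\sigma_k$ and $\sigma_k^z\mathbf Y_{[k+1,l]}$.

For the second, applying $P_lP_{\rm a}$ to $\mathbf M\mathbf Y$ gives the same expression on $[k,l-1]$, plus $O^z_{[k,l-1]}$. Equation (4.7) gives $P_lO^z_{[k,l]}=(1-\nu)O^z_{[k,l-1]}$. The extra term therefore cancels.

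*Step 3: $nG_n\to\infty$.* We have $\|o_r/r\|\le1$. By (4.11), the projection of $o_r/r$ onto any fixed window tends to zero. So $o_r/r\to0$ weakly. Choose a finite convex combination with $\|\sum_rc_ro_r/r\|\le\vartheta$, and put

$$X_{[k,l]}=\sum_r\frac{c_r}rX^{(r)}_{[k,l]},\qquad \vec v_l=\sum_r\frac{c_r}r\,\vec O_{[0,l]},\qquad \vec v_{-1}=0 .$$

By rotation invariance, every component of $\vec v_l$ satisfies $\|v_l^\alpha\|\le\vartheta$ and $\|v_l^\alpha\|_\infty\le1$. The operator $X=X_{[0,n+1]}$ is admissible, and $|J(X)|\ge4$ by (4.14).

The norm of $X_{[k,l]}$ depends only on $l-k$. By (4.15) and Pythagoras' theorem,

$$\|\Pi_LX\|^2=\|\Pi_RX\|^2=\|Q_{n+1}X_{[0,n+1]}\|^2+\|Q_nX_{[0,n]}\|^2. \tag{4.16}$$

From the definition of $\mathbf X$,

$$Q_lX_{[0,l]}=\sigma_l^z\sum_{x=0}^{l-1}\vec v_{x-1}\cdot\vec\sigma_x+\Big(\sum_{x=0}^{l-1}\sigma_x^z\Big)\vec v_{l-1}\cdot\vec\sigma_l+\text{remainder}.$$

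The remainder is bounded by a constant $C_\vartheta$ independent of $l$. The first sum has orthogonal terms, so its norm is at most $\vartheta\sqrt{3l}$.

For the second term use Hölder's inequality with the norms $\|A\|_4=\tau((A^\dagger A)^2)^{1/4}$. We have $\|\sum_{x<l}\sigma_x^z\|_4\le3^{1/4}\sqrt l$ and $\|v^\alpha_{l-1}\|_4\le\sqrt\vartheta$. So this term has norm at most $C\sqrt{\vartheta l}$.

Lemma 4 with $\beta=0$ now gives

$$4\le C\sqrt{G_n}\,\big(\sqrt{\vartheta n}+C_\vartheta\big).$$

Thus $\liminf nG_n\ge c/\vartheta$ for every $\vartheta$, which proves the claim. $\square$

### 4.4. Finite bias

**Proof of Theorem 3.** Constants in this proof may also depend on $\mu$.

The support of a steady state is invariant under the jump operators. These form a set closed under adjoints, so stationarity makes the support invariant under $H$ as well. By (3.1), the support projection is the identity. Hence every steady state is faithful. Two distinct steady states would produce a non-faithful one on the line through them, so the steady state $\rho$ is unique.

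We first bound the distance from local equilibrium by the entropy production [26]. Let $\rho_a$ be the eigenvalues of $\rho$, and take matrix elements in its eigenbasis. For $A=\sigma_1^+$ and for $A=\sigma_n^-$, conservation of magnetization gives

$$j=4\varepsilon\sum_{a,b}|A_{ab}|^2(p_+\rho_b-p_-\rho_a).$$

Together with ${\rm Tr}(\mathcal L_\mu\rho\,\log\rho)=0$, this yields

$$\sum_{A}\sum_{a,b}|A_{ab}|^2(p_+\rho_b-p_-\rho_a)\log\frac{p_+\rho_b}{p_-\rho_a}=\frac j{2\varepsilon}\log\frac{p_+}{p_-}.$$

In particular $j\ge0$. Put $B=\sqrt{p_+}\,A\sqrt\rho-\sqrt{p_-}\,\sqrt\rho\,A$. The inequality $(x-y)\log(x/y)\ge4(\sqrt x-\sqrt y)^2$ gives ${\rm Tr}\,B^\dagger B\le Cj$.

Write $\approx$ for equality up to $C\sqrt j$ in trace norm. Then

$$p_+A\rho-p_-\rho A=\sqrt{p_+}\,B\sqrt\rho+\sqrt{p_-}\,\sqrt\rho\,B\approx0 . \tag{4.17}$$

In $2\times2$ blocks on site $1$, this says $\rho_{\downarrow\uparrow}\approx0$ and $p_+\rho_{\downarrow\downarrow}\approx p_-\rho_{\uparrow\uparrow}$. So $\rho\approx\pi_+\otimes\rho'$, where $\pi_\pm=(1\pm\mu\sigma^z)/2$ and $\rho'={\rm Tr}_1\rho$. The same holds at site $n$ with $\pi_-$. It follows that $\mathcal D_L\rho\approx0$, $\mathcal D_R\rho\approx0$ and $[H,\rho]\approx0$.

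The $\downarrow\uparrow$ block of $[H,\pi_+\otimes\rho']$ is $2(p_+\sigma_2^+\rho'-p_-\rho'\sigma_2^+)$. Thus (4.17) also holds for $\rho'$ at site $2$, and symmetrically at site $n-1$. Resetting a site to a fixed state is a contraction in trace norm. Applying the four resets in turn gives

$$\rho\approx\pi_+\otimes\pi_+\otimes\rho''\otimes\pi_-\otimes\pi_- \tag{4.18}$$

for some state $\rho''$.

Now let $E=\sum_{x=2}^{n-1}[h_{x-1,x},h_{x,x+1}]$. Appendix B shows that

$$[H,E]=V_{n-1,n}-V_{12},\qquad V=4(1+\Delta^2)(\sigma^x\otimes\sigma^x+\sigma^y\otimes\sigma^y)+8\Delta\,\sigma^z\otimes\sigma^z. \tag{4.19}$$

We have $\|Q_1(ME)\|_\infty+\|Q_n(ME)\|_\infty\le Cn$. Also $P_1\mathcal D_L\rho=P_n\mathcal D_R\rho=0$. Stationarity therefore implies

$$|{\rm Tr}\,\rho\,[H,ME]|\le Cn\sqrt j .$$

The operator $[H,ME]=M(V_{n-1,n}-V_{12})$ has operator norm at most $Cn$. So $\rho$ can be replaced by the right side of (4.18) with an error of the same order.

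Let $m$ be the mean magnetization of $\rho''$. Use $(\sigma_1^z+\sigma_2^z)V_{12}=8\Delta(\sigma_1^z+\sigma_2^z)$. In the product state, the expectations of $MV_{12}$ and $MV_{n-1,n}$ are

$$8\Delta\big(2\mu+\mu^2(m-2\mu)\big)\qquad\text{and}\qquad8\Delta\big(-2\mu+\mu^2(m+2\mu)\big).$$

The unknown $m$ cancels in their difference. We obtain $32\Delta\,\mu(1-\mu^2)\le Cn\sqrt j$. $\square$

## 5. Discussion

### 5.1. Other baths

Inequality (3.1) concerns only the Hamiltonian, so integrability of the boundary plays no role. Suppose each end spin carries an arbitrary unital Lindblad generator $\mathcal D_x$, possibly with a magnetic field, such that ${\rm Re}\langle f,\mathcal D_xf\rangle\le-c\|Q_xf\|^2$. Then $\mathcal D_xf=\mathcal D_xQ_xf$, and the proof of (3.2) at $\mu=0$ applies unchanged.

The interaction, on the other hand, is essential to the argument. At $\Delta=0$ a passing magnon displaces nothing, and one has to use free fermions instead [10, 11].

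### 5.2. What is not proved

The exponent $8$ in Theorem 1 is unlikely to be optimal. The theorem also requires $|\mu|\le cn^{-4}$, because the flux identity uses the invariance of the trace. Polynomial relaxation at a fixed nonzero bias remains open.

Theorem 2(ii) excludes both ballistic transport and Fourier's law, but it gives no rate. It does not establish the law $G_n\sim n^{-1/2}$ observed in [3]. Theorem 3 excludes an exponentially small current for $0<\mu<1$, but its exponent is not claimed to be sharp.

### 5.3. Conclusion

The Lax operator behind the exact steady state of the maximally driven chain also controls the open chain where no exact solution is known. A reducible auxiliary representation shows that the two end spins observe the whole interacting chain at polynomial cost. Auxiliary spins of arbitrarily large size show that the steady-state transport of the isotropic chain is anomalous.

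## Appendix A. Proof of Lemma 1

Put $a_0=[u]_\eta$, $a_\pm=[u\pm1]_\eta$ and $\chi=\cosh\eta u$. Then

$$a_++a_-=2\Delta a_0,\qquad a_+-a_-=2\chi,\qquad a_0^2=a_+a_-+1 .$$

*Property (a).* Consider $\Lambda=L_{\rm a}(u-\frac12)L_{\rm b}(u+\frac12)$, with two auxiliary spins $1/2$. Let $t=|{\uparrow\downarrow}\rangle+|{\downarrow\uparrow}\rangle$ and $e=|{\uparrow\downarrow}\rangle-|{\downarrow\uparrow}\rangle$ in the auxiliary space. The four physical entries of $\Lambda$ act as follows.

| | $\lvert\uparrow\uparrow\rangle$ | $t$ | $\lvert\downarrow\downarrow\rangle$ | $e$ |
|---|---|---|---|---|
| $\Lambda_{\uparrow\uparrow}$ | $a_0a_+\lvert\uparrow\uparrow\rangle$ | $a_0^2\,t$ | $a_0a_-\lvert\downarrow\downarrow\rangle$ | $a_+a_-e+t$ |
| $\Lambda_{\downarrow\downarrow}$ | $a_0a_-\lvert\uparrow\uparrow\rangle$ | $a_0^2\,t$ | $a_0a_+\lvert\downarrow\downarrow\rangle$ | $a_+a_-e-t$ |
| $\Lambda_{\uparrow\downarrow}$ | $a_0\,t$ | $2\Delta a_0\lvert\downarrow\downarrow\rangle$ | $0$ | $2\chi\lvert\downarrow\downarrow\rangle$ |
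| $\Lambda_{\downarrow\uparrow}$ | $0$ | $2\Delta a_0\lvert\uparrow\uparrow\rangle$ | $a_0\,t$ | $-2\chi\lvert\uparrow\uparrow\rangle$ |

Use the $u$-independent basis $|+\rangle=|{\uparrow\uparrow}\rangle$, $|0\rangle=t/\sqrt{2\Delta}$, $|-\rangle=|{\downarrow\downarrow}\rangle$, $e$, and declare it orthonormal. Then $\mathbf L=\Lambda/(a_+a_-)$ has the form (3.6), with

$$U=\frac{a_0}{a_+a_-}L^{(1)}(u),\qquad w=\frac1{a_+a_-}\big(-2\chi\sigma^-,\ \sqrt{2\Delta}\,\sigma^z,\ 2\chi\sigma^+\big)^T. \tag{A.1}$$

Here $L^{(1)}$ is (2.5) for spin 1, with the nonzero entries of $S^\pm$ equal to $\sqrt{2\Delta}$. Property (a) follows from Section 2.1.

Now take $u=\frac12+i\lambda$, with $\lambda>0$ so small that $\theta=[2i\lambda]_\eta/(2i)>0$. The numbers $a_0,a_\pm,\chi$ are then nonzero.

*Property (b).* We have $\bar a_-=-a_0$ and

$$|a_+|^2-|a_0|^2=[\tfrac32]_\eta^2-[\tfrac12]_\eta^2=2\Delta .$$

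The operator $L^{(1)}$ has two $1\times1$ blocks equal to $a_+$. Its two $2\times2$ blocks have diagonal entries $a_0,a_-$ and off-diagonal entries $\sqrt{2\Delta}$. Hence $L^{(1)}/a_+$ is unitary. So is $U$, because $|a_0|=|a_-|$.

Differentiating $UU^\dagger=1$ in $\lambda$, with $\partial_\lambda U=i\partial_uU$, shows that $U'U^\dagger$ is Hermitian.

*Property (c).* From (A.1),

$$\varkappa_0=-\frac{\cosh\eta(u+1)}{a_+}-\frac{\cosh\eta(u-1)}{a_-},\qquad \varkappa_\pm=\varkappa_0+(\Delta^2-1)\frac{a_0}\chi .$$

For ${\rm Im}\,x=\lambda$, the addition formula gives ${\rm Im}\big([x]_\eta\,\overline{\cosh\eta x}\big)=\theta$. It also gives $|\chi|^2+(\Delta^2-1)|a_0|^2=\cosh\eta(u+\bar u)=\Delta$. Therefore

$${\rm Im}\,\varkappa_0=\theta\Big(\frac1{|a_+|^2}+\frac1{|a_0|^2}\Big)>0,\qquad {\rm Im}\,\varkappa_\pm=\theta\Big(\frac1{|a_+|^2}+\frac\Delta{|a_0|^2|\chi|^2}\Big)>0 .$$

*Property (d).* Since $U$ is unitary, it suffices to show that $\sigma\mapsto P(U^\dagger\sigma U)$ is injective on traceless matrices. The images of $\sigma^z,\sigma^+,\sigma^-$ change $S^z$ by $0,1,-1$, respectively. It is thus enough that each image is nonzero. Direct evaluation gives

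$$\langle+|P(U^\dagger\sigma^zU)|+\rangle=\frac{|a_+|^2+2\Delta-|a_-|^2}{2|a_+|^2}=\frac{2\Delta}{|a_+|^2},$$

$$\langle+|P(U^\dagger\sigma^+U)|0\rangle=\frac{\sqrt{2\Delta}\,(\bar a_++a_0)}{2|a_+|^2}=\frac{\sqrt{2\Delta}\,\bar\chi}{|a_+|^2}.$$

Both are nonzero, and the case of $\sigma^-$ follows by taking adjoints. $\square$

## Appendix B. Verification of (4.19)

This is Reshetikhin's identity [27]. Write $h=\sum_aJ_a\sigma^a\otimes\sigma^a$ with $(J_x,J_y,J_z)=(1,1,\Delta)$. Then

$$[h_{12},h_{23}]=2i\sum_{a,b,c}\epsilon_{abc}J_aJ_b\,\sigma_1^a\sigma_2^c\sigma_3^b .$$

Commute this with $h_{12}$ and with $h_{23}$. The terms proportional to $J_xJ_yJ_z\,\sigma_1^b\sigma_3^b$ cancel in the sum, leaving

$$[h_{12}+h_{23},[h_{12},h_{23}]]=V_{23}-V_{12},\qquad V=4\sum_bJ_b\Big(\sum_{a\ne b}J_a^2\Big)\sigma^b\otimes\sigma^b .$$

In $[H,E]$, the terms with three distinct consecutive bonds cancel by the Jacobi identity, because the two outer bonds commute. The remaining terms telescope to (4.19).

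## References

[1] G. Lindblad, Commun. Math. Phys. **48**, 119 (1976); V. Gorini, A. Kossakowski and E. C. G. Sudarshan, J. Math. Phys. **17**, 821 (1976).

[2] T. Prosen and M. Žnidarič, J. Stat. Mech. P02035 (2009).

[3] M. Žnidarič, Phys. Rev. Lett. **106**, 220601 (2011).

[4] T. Prosen, Phys. Rev. Lett. **107**, 137201 (2011).

[5] T. Prosen, E. Ilievski and V. Popkov, *Exterior integrability: Yang–Baxter form of nonequilibrium steady state density operator*, arXiv:1304.7944.

[6] T. Prosen, Phys. Rev. Lett. **106**, 217206 (2011).

[7] T. Prosen and E. Ilievski, Phys. Rev. Lett. **111**, 057203 (2013).

[8] V. Popkov, X. Zhang, C. Presilla and T. Prosen, arXiv:2408.09302.

[9] M. Žnidarič, *Relaxation times of dissipative many-body quantum systems*, Phys. Rev. E **92**, 042143 (2015).

[10] T. Prosen, New J. Phys. **10**, 043026 (2008).

[11] Y. Zhan, Z. Ding, J. Huhn, J. Gray, J. Preskill, G. K.-L. Chan and L. Lin, arXiv:2503.15827.

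[12] D. Fang, J. Lu and Y. Tong, *Mixing time of open quantum systems via hypocoercivity*, Phys. Rev. Lett. **134**, 140405 (2025).

[13] B. Li and J. Lu, arXiv:2406.09115.

[14] *Noise placement and global mixing in open quantum systems*, arXiv:2612.13133.

[15] G. Benenti, G. Casati, T. Prosen, D. Rossini and M. Žnidarič, Phys. Rev. B **80**, 035110 (2009).

[16] B. Sutherland, J. Math. Phys. **11**, 3183 (1970).

[17] P. P. Kulish, N. Yu. Reshetikhin and E. K. Sklyanin, Lett. Math. Phys. **5**, 393 (1981).

[18] E. Mourre, Commun. Math. Phys. **78**, 391 (1981).

[19] D. Wei, *Diffusion and mixing in fluid flow via the resolvent estimate*, Sci. China Math. **64**, 507 (2021).

[20] M. Ziman, P. Štelmachovič, V. Bužek, M. Hillery, V. Scarani and N. Gisin, Phys. Rev. A **65**, 042105 (2002).

[21] A. Gaudillière and C. Landim, Probab. Theory Relat. Fields **158**, 55 (2014).

[22] E. Ilievski, M. Medenjak and T. Prosen, Phys. Rev. Lett. **115**, 120601 (2015).

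[23] T. Prosen, Phys. Rev. E **89**, 012142 (2014).

[24] M. Medenjak, C. Karrasch and T. Prosen, Phys. Rev. Lett. **119**, 080602 (2017).

[25] E. Ilievski, J. De Nardis, M. Medenjak and T. Prosen, Phys. Rev. Lett. **121**, 230602 (2018).

[26] H. Spohn, J. Math. Phys. **19**, 1227 (1978).

[27] M. P. Grabowski and P. Mathieu, J. Phys. A **28**, 4777 (1995).
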